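# An exact edge-coloured Dirac theorem, and the Bollobás–Erdős conjecture for large $n$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a graph with vertex set $V$, $|V|=n$, and edge-colouring $c$. A subgraph is *properly coloured* (PC) if adjacent edges have different colours. Let $\delta^c(G)$ be the minimum number of colours at a vertex, and let $\Delta_{\rm mon}(G)$ be the maximum number of edges of one colour at a vertex. Let $\delta_1^c(G)$ be the largest $r$ such that, for every vertex $v$ and colour $\kappa$, at least $r$ edges at $v$ avoid $\kappa$. Then $\delta^c-1\le\delta_1^c\le\delta-1$ if $G$ has no isolated vertex.

**Previous results.** The following are known for fixed $\varepsilon>0$ and large $n$.

* Lo [11] proved that $\delta_1^c(G)\ge(2/3+\varepsilon)n$ forces PC cycles of all lengths $3,\dots,n$.
* Lo [13] proved that $\delta^c(G)\ge(1/2+\varepsilon)n$ forces a PC cycle of length at least $\min\{n,\lfloor3\delta^c(G)/2\rfloor\}$. In particular, $\delta^c(G)\ge2n/3$ forces a PC Hamilton cycle.
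* Bollobás and Erdős [2] conjectured in 1976 that $\Delta_{\rm mon}(K_n)<\lfloor n/2\rfloor$ forces a PC Hamilton cycle. After work of Chen and Daykin, Shearer, and Alon and Gutin, Lo [12] proved this for $\Delta_{\rm mon}(K_n)\le(1/2-\varepsilon)n$.
* Behague, Di Braccio, Granet and Lo [1] found a PC Hamilton cycle when $\delta(G)\ge\beta n$ for fixed $\beta>1/2$ and $\Delta_{\rm mon}(G)\le(1-\varepsilon)(\beta+\sqrt{2\beta-1})n/4$.

**New results.** We determine the exact trade-off between $\delta$ and $\delta_1^c$.

**Theorem 1.** *There is $n_0$ such that, for all integers $n\ge n_0$ and $n/2\le r<d<n$, the following are equivalent.*

(a) *Every edge-coloured $n$-vertex graph with $\delta(G)\ge d$ and $\delta_1^c(G)\ge r$ has a PC Hamilton cycle.*

(b) $\displaystyle dr>\binom d2+\binom{2n-2d-1}2.$

If $d\ge4n/5$, then $2dr\ge dn\ge d^2+4(n-d)^2$, so (b) holds.

**Corollary 2.** *For large $n$, the conditions $\delta(G)\ge4n/5$ and $\delta^c_1(G)\ge n/2$ force a PC Hamilton cycle. In particular, the Bollobás–Erdős conjecture holds for all sufficiently large $n$.*

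At the other end of the range, we remove the $\varepsilon$ from the main theorem of [11] and strengthen its conclusion.

**Theorem 3.** *If $n$ is large and $\delta_1^c(G)\ge2n/3-1$ (for example, if $\delta^c(G)\ge2n/3$), then every vertex lies on a PC cycle of every length $3,\dots,n$.*

The construction in Section 2 shows that this bound is sharp. With $d=n-1$, it also shows that (a) fails whenever $r\le n/2-1$. For $n\equiv1\pmod4$, a regular red/blue colouring of $K_n$ shows that (a) fails for $r=(n-1)/2$. So for large $n$ we leave only the value $r=(n-1)/2$ with $n\equiv3\pmod 4$ undecided. We do not estimate $n_0$.

**Method and credit.** We describe obstructions by dual solutions of a flow problem, called barriers. Without a barrier we use absorption [15], first applied to this problem in [11, 12]. Our version combines robust components [8], lattice-based absorption [6] and zigzag absorbers of the kind used in [14]. We then show that there are only four kinds of barrier and treat each exactly. One of them generalises the extremal case of [13].

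## 2. Preliminaries

To prove (b)⇒(a), we take a sequence of counterexamples with $n\to\infty$ and pass to subsequences freely. "Almost all" means all but $o(n)$ vertices, or all but $o(n^2)$ pairs. Let $r/n\to\rho$ and $d/n\to\tau=1-\alpha$. By (b), $2\rho\tau\ge\tau^2+4\alpha^2$. Since $1/2\le\rho\le\tau$,
$$\alpha\le1/3,\qquad 2\rho-1\ge\alpha(4\alpha/\tau-1).\tag{1}$$
In particular, $\rho=1/2$ implies $\alpha\le1/5$. As $r\ge n/2$, each colour occupies fewer than $n/2$ edges at a vertex, and **every vertex sees at least three colours**.

Besides textbook results, we use the following.

* **(T1)** [7] Fix $k$. Suppose a $k$-uniform hypergraph has a fractional matching of total weight $t$ in which every pair of vertices receives weight $o(1)$. Then it has a matching of size $(1-o(1))t$.
* **(T2)** [5] An $m$-vertex digraph with minimum semidegree at least $m/2$ is Hamiltonian.
* **(T3)** [4] A digraph with independence number $k$ can be partitioned into at most $k$ directed paths.
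* **(T4)** An $m$-vertex digraph with minimum semidegree $\Omega(m)$ is Hamiltonian for large $m$ if deleting $o(m)$ vertices leaves an oriented graph with minimum semidegree $(1/2-o(1))m$. Indeed, that oriented graph is a robust outexpander [9, Lemma 13.1], adding $o(m)$ vertices preserves this, and robust outexpanders of linear semidegree are Hamiltonian [10].

**Lemma 4.** *Let two or three disjoint sets of size $\Omega(n)$ cover almost all of $V$, and choose an edge $e_v$ at each of their vertices $v$. Then there are $v,v'$ in different sets such that $e_v,e_{v'}$ are disjoint or form a two-edge PC path from $v$ to $v'$.*

*Proof.* Write $e_v=vu_v$ and label $v$ by $(u_v,c(e_v))$. If the lemma fails, any two vertices from different sets have equal labels, apart from the at most $n$ pairs $\{v,u_v\}$. Hence almost all vertices have the same label. This gives $n-o(n)$ edges of one colour at one vertex, a contradiction. ∎

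### Potentials

A *potential* gives each vertex integers $-1\le\lambda(v)\le\mu(v)\le1$ and a colour $f(v)$. If $\lambda(v)=\mu(v)$, we take $f(v)$ to be a colour not used in $G$. Put $\phi(v,\kappa)=\mu(v)$ if $\kappa=f(v)$, and $\phi(v,\kappa)=\lambda(v)$ otherwise. The *weight* of $v$ is $\omega(v)=\lambda(v)+\mu(v)$. There are six classes of vertices:

| class | $Y$ | $P$ | $Z$ | $W$ | $X$ | $S$ |
|---|---|---|---|---|---|---|
| $(\lambda,\mu)$ | $(-1,-1)$ | $(-1,0)$ | $(-1,1)$ | $(0,0)$ | $(0,1)$ | $(1,1)$ |
| $\omega$ | $-2$ | $-1$ | $0$ | $0$ | $1$ | $2$ |

The *value* of an edge $uv$ is $\phi(u,c(uv))+\phi(v,c(uv))$, and the edge is *negative* if its value is. The values on a PC 2-factor sum to at most $\omega(V)$.

For an edge $uv$, write $u\to v$, and call this an *arc*, if $c(uv)\ne f(u)$. Write $u\leftrightarrow v$ if both arcs exist. Write $u\Rightarrow v$ if $c(uv)=f(v)\neq f(u)$. Every vertex has outdegree at least $r$, and directed $\Rightarrow$-paths are PC. We repeatedly use the following immediate fact.

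**Arc rule.** Suppose $u\to v$ and $uv$ is not negative.

* If $u\in Y\cup P\cup Z$, then either $v\in S$, or $v\in X\cup Z$ and $u\Rightarrow v$.
* If $u\in X$, then either $v\in S\cup X\cup W$, or $v\in P\cup Z$ and $u\Rightarrow v$.

A *barrier* is a sequence of potentials with $\omega(V)\le o(n)$, with $o(n^2)$ negative edges, and with $\Omega(n)$ vertices outside $W$.

### Proof of (a)⇒(b)

This construction interpolates between those of [11] and [3]. Suppose $1\le r<d<n$ and (b) fails. Take disjoint sets with $|Y|=n-d$, $|X|=\min\{d,2|Y|-1\}$ and $|Z|=d-|X|$.

Let $J$ consist of all pairs in $X\cup Z$ that meet $Z$. Then $e(J)\le d(d-1-r)$. No subgraph of $J$ has larger average degree than $J$, since adding the missing vertices of $Z$, and then those of $X$, never lowers it. By Hall's theorem, $J$ has an orientation with all indegrees at most $d-1-r$.

Add all arcs from $Y$ to $X\cup Z$, and colour each arc by its head. Make $X$ a clique with new, distinct colours. The resulting graph has $\delta\ge d$ and $\delta^c\ge r+1$. The potential with these classes, and $f(v)=v$ on $X\cup Z$, has no negative edge and has weight $|X|-2|Y|<0$. So there is no PC 2-factor. ∎

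## 3. Graphs without a barrier

**Proposition 5.** *Suppose $\delta_1^c(G)\ge n/2$, $\delta(G)\ge(2/3-o(1))n$, and no subsequence has a barrier. Then $G$ has a PC Hamilton cycle for large $n$.*

By hypothesis there is a constant $0<\gamma<1/100$ such that, for large $n$:

$(*)$ No potential has weight at most $2\gamma n$, at most $8\gamma n^2$ negative edges, and at least $n/3$ vertices outside $W$.

### Covering

**Lemma 6.** *If $|U|\le\gamma n$, then $G-U$ can be partitioned into $o(n)$ PC paths.*

*Proof.* Put $n'=n-|U|$. Form a network containing, for each ordered edge $(u,v)$ of $G-U$ with colour $\kappa$, the path
$$\text{source},\ u,\ (u,\kappa),\ (v,\kappa)',\ v',\ \text{sink}.$$
Its five arcs have capacities $2,1,n^{-1/2},1,2$. Coinciding arcs are identified.

Suppose that, along a subsequence, there is a cut of capacity $2n'-\Omega(n)$. Let $L(v,\kappa)$ indicate whether the cut meets the path from the source to $(v,\kappa)$, and define $L'$ likewise on the sink side. According as the cut arcs at $v$ on the source side have capacity $0$, $1$ or at least $2$, the function $L(v,\cdot)$ is zero, the indicator of one colour, or at most $1$.

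Hence $L+L'-1\le\phi$ for a potential in which $\omega(v)+2$ is at most the capacity of the non-middle cut arcs at $v$. (For indicators of two different colours, use class $W$.) Its weight is $-\Omega(n)$. Every negative edge has one of its two middle arcs in the cut, so there are at most $2n^{3/2}$ negative edges.

Put $U$ into class $S$. Some vertex with $\lambda=-1$ has $o(n)$ negative edges, and so has $n/2-o(n)$ neighbours with $\mu=1$. This contradicts $(*)$.

So there is a flow of value $2n'-o(n)$. Let $x_e\le n^{-1/2}$ be the mean flow on the two middle arcs of $e$. At each vertex these weights total at most $2$, and each colour has weight at most $1$. Raise the total to $2$ using two dummy edges of equal weight and new colours. The dummy weights sum to $o(n)$.

At a vertex $v$, repeatedly merge the two lightest groups of colours until three groups remain. Their weights $t_1,t_2,t_3$ are at most $1$. For edges $e,e'$ of positive weight in different groups $i,j$, put
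$$m_v(e,e')=\frac{t_i+t_j-1}{t_it_j}\,x_ex_{e'},$$
and otherwise put $m_v(e,e')=0$. Then $m_v$ is symmetric, $0\le m_v(e,e')\le x_ex_{e'}$, and $\sum_{e'}m_v(e,e')=x_e$.

Place mass $x_e$ on each orientation of each real edge. Mass entering $v$ along $e$ continues along $e'$ in proportion $m_v(e,e')/x_e$, and is lost if $e'$ is a dummy. By induction, each oriented edge $e$ carries at most $x_e$ at each step, and each step loses $o(n)$.

For fixed $k$, we obtain mass $2n'-o(n)$ on PC walks with $k$ vertices. Prescribing the vertex in one position leaves mass at most $2$. Prescribing two positions leaves at most $2n^{-1/2}$. So walks with repeated vertices have mass $o(n)$. Discard them, divide by $2k$, and apply (T1). This covers all but $o(n)$ vertices by disjoint PC $k$-vertex paths. As $k$ is arbitrary, the lemma follows. ∎

### Connecting

**Lemma 7.** *Let $|U|\le\gamma n$, let $u\neq v$ be vertices, and let $\kappa,\kappa'$ be colours. There is a PC $u$–$v$ path of length $O(1)$ whose interior avoids $U$, whose first edge avoids $\kappa$, and whose last edge avoids $\kappa'$.*

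*Proof.* We first prove a claim.

*Claim.* Let $|U'|\le2\gamma n$. Let $I\subseteq V\setminus U'$ have size at least $n/4$, with a colour $f(a)$ given for each $a\in I$. Then $G-U'$ has a nontrivial PC path of bounded length with both ends in $I$, whose edge at each end $a$ avoids $f(a)$.

Suppose not, and define arcs using $f$ as before. Put $I_0=I$. Obtain $I_{i+1}$ from $I_i$ by adding every new vertex $b\notin U'$ that receives at least $\sqrt n$ arcs of one colour from $I_i$, and let $f(b)$ be such a colour. Do this $k=\lceil1/\gamma\rceil$ times.

Working backwards greedily, every vertex of $I_k$ can be reached from $I$ by a $\Rightarrow$-path of length at most $k$ avoiding any $O(1)$ other vertices. Hence $I_k$ contains no pair $a\leftrightarrow b$, and no vertex outside $U'$ receives arcs of two colours from $I_k$. In either event, two disjoint such paths would combine into the required path.

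Choose $i<k$ with $|I_{i+1}\setminus I_i|\le\gamma n$. At most $n^{3/2}$ arcs go from $I_i$ to $V\setminus(I_{i+1}\cup U')$. So $I_i$ spans at least $|I_i|(1/2-4\gamma)n$ arcs, at most one per pair. Thus $|I_i|\ge(1-8\gamma)n$, and at least $(1/2-8\gamma)n^2$ pairs satisfy $a\Rightarrow b$. Putting every vertex in class $Z$ contradicts $(*)$. This proves the claim.

In each application below, $U'$ consists of $U$, $u$, $v$ and the vertices already used. Apply the claim to the neighbours $a$ of $u$ with $c(ua)\ne\kappa$, taking $f(a)=c(ua)$. An end $u'$ of the resulting path can be reached from $u$ by two short PC paths that avoid $\kappa$ at $u$ and arrive in different colours. Find $v'$ for $v$ in the same way.

It now suffices to join $u'$ to $v'$ by any short PC path through unused vertices. They have at least $n/4$ unused common neighbours $a$. If $c(u'a)\ne c(v'a)$ for one of them, we are done. Otherwise apply the claim with $f(a)=c(u'a)=c(v'a)$. ∎

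### Proof of Proposition 5

**Step 1: ports.** Let $c_1(v),c_2(v)$ be the two most frequent colours at $v$. Give $v$ two *ports*, where port $i$ *admits* the edges at $v$ that avoid $c_i(v)$. Define a graph $H$ on the $2n$ ports by joining a port of $u$ to a port of $v$ when both admit $uv$. Then $\delta(H)\ge n/2$. Moreover:

$(\dagger)$ If a port of $v$ admits $e$ and $e'$, then at least $n/4$ edges at $v$ avoid both $c(e)$ and $c(e')$.

This is clear if $c(e)=c(e')$. Otherwise we may assume $c(e')\notin\{c_1(v),c_2(v)\}$. Then $c(e')$ is no more frequent than the colour the port forbids, so it occupies at most half of the edges avoiding $c(e)$.

Partition the ports into *components* of size $\Omega(n)$ with $o(n^2)$ edges between them, taking their number $q$ as large as possible over all subsequences. Each has at least $n/2-o(n)$ ports, so $q\le4$.

**Step 2: odd walks.** We show that, for any sets $A,A'$ of at least $n/24$ ports in a component $K$, there is a bounded even $k$ for which $H$ has $\Omega(n^k)$ walks on $k$ ports from $A$ to $A'$. The constants do not depend on $A,A'$.

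Consider the bipartite double cover of $H[K]$, on $K\times\{0,1\}$. Suppose that, along a subsequence, it has a cut with $o(n^2)$ edges and both sides of size at least $n/100$. Write one side as $(J_0\times\{0\})\cup(J_1\times\{1\})$. Maximality of $q$ gives $|J_0\triangle J_1|=\Omega(n)$. The function $g=\mathbf 1_{J_0}-\mathbf 1_{J_1}$ sums to zero on almost every edge of $H$. Changing its sign if necessary, assume $\sum g\le0$.

Let $\lambda(v)\le\mu(v)$ be the values of $g$ on the ports of $v$. If they differ, let $f(v)$ be the colour forbidden by the port of value $\lambda(v)$. The value of any edge of $G$ then equals the sum of $g$ on some edge of $H$ above it. So we have a barrier, a contradiction.

Hence all such cuts have at least $\beta n^2$ edges, for some constant $\beta>0$. Start with $A\times\{0\}$ and repeatedly add all nodes with at least $\beta n/8$ neighbours in the current set. Each round adds at least $\beta n/8$ nodes until fewer than $n/100$ remain. After boundedly many rounds the set contains $\Omega(n)$ nodes of $A'\times\{1\}$. Tracing back gives the walks.

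**Step 3: parity switches.** The *profile* of a vertex is the set of components containing its ports. A profile is *common* if $\Omega(n)$ vertices have it. Almost every vertex $v$ is *regular*, meaning that its profile is common and its ports each have $o(n)$ edges to other components.

Suppose $v$ is regular with a two-element profile. Both ports admit every edge avoiding $c_1(v)$ and $c_2(v)$, so there are only $o(n)$ such edges. Therefore each of these two colours occupies $n/2-o(n)$ edges at $v$. In particular, $v$ has degree $n-o(n)$, so its profile meets every common profile.

If $q\ge2$, some common profile has two elements, because $\delta(G)\ge(2/3-o(1))n$. The common two-element profiles therefore form a star or a triangle spanning the components. Suppose $q\ge3$.

* In a triangle, no singleton profile can be common.
* In a star, no leaf is a common singleton profile. So each edge is the profile of at least $n/2-o(n)$ vertices, and there are only two leaves.

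In both cases $q=3$ and almost all vertices have two-element profiles.

At each vertex $v$ choose an edge $e_v$ avoiding $c_1(v)$ and $c_2(v)$. Using Lemma 4 if $q=3$, choose $q-1$ regular vertices, the *switches*, whose profiles form a spanning tree on the components. We choose them so that their edges $e_v$ form a PC linear forest $F_0$ in which each switch is an end.

**Step 4: sockets.** Give every PC path two *sockets*, which are sets of edges.

* At an end of a nontrivial path, the socket consists of the edges avoiding the colour of the end edge.
* For a one-vertex path, fix two sets of at least $n/6$ incident edges with no colour in common. They exist by merging the colours into three groups, each with at most half of the edges.

For each socket $\sigma$, fix a component $K(\sigma)$ and a set $A(\sigma)\subseteq K(\sigma)$ of at least $n/24$ ports, each admitting an edge of $\sigma$ at its far end.

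At a switch $v$ we instead allow a choice of two sockets: the edges of colour $c_1(v)$, or those of colour $c_2(v)$. By regularity, we may take their components to be the two members of the profile of $v$. There are $O(n^2)$ sockets in all.

**Step 5: absorbers.** A *demand* is a list $(\sigma_i,\sigma_i')_{i=1}^j$ of pairs of sockets, with $j\le3$ and $K(\sigma_i)=K(\sigma_i')$. A tuple of distinct vertices $(a_1,\dots,a_{2m},b_1,\dots,b_{2m})$ *suits* it if the following hold.

* The sequence $a_1,\dots,a_{2m}$ splits into $j$ consecutive blocks, each a path of even order, not necessarily PC.
* The first and last vertices of block $i$ are far ends of edges of $\sigma_i$ and $\sigma_i'$ respectively.
* Each $a_kb_k$ is an edge whose colour differs from those of the two edges just specified at $a_k$.

By Step 2 and $(\dagger)$, each demand is suited by $\Omega(n^{4m})$ tuples for some bounded $m$.

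For each such $m$, select each $4m$-tuple independently with probability $\eta n^{1-4m}$, where $\eta$ is a small constant. By the Chernoff and Markov inequalities, some outcome has $O(\eta n)$ tuples, $O(\eta^2n)$ intersecting pairs, and $\Omega(\eta n)$ tuples suiting each demand. Delete the tuples that meet another tuple, meet $F_0$, or suit no demand. Each demand retains $\Omega(\eta n)$ tuples.

In each remaining tuple, use Lemma 7 to connect $b_k$ to $b_{2m+2-k}$ for $2\le k\le m$, compatibly with the edges $a_kb_k$. Adding either
$$\{a_1a_2,a_3a_4,\dots,a_{2m-1}a_{2m}\}\quad\text{or}\quad\{a_2a_3,a_4a_5,\dots,a_{2m}a_1\}$$
to these connections and the edges $a_kb_k$ gives a single zigzag path from $b_1$ to $b_{m+1}$. With the first set it is a PC path of $G$. Join all these PC paths into a PC cycle $C$ by Lemma 7. For small $\eta$, all connections can be made disjoint from each other and from $F_0$, with $|C|\le\gamma n/2$.

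Let $Q_1,\dots,Q_j$ be disjoint PC paths outside $C$, where $Q_i$ has sockets $\sigma_i'$ and $\sigma_{i+1}$ (indices modulo $j$). Any tuple suiting the demand can absorb them: use the second set of pairs, replacing the pair between blocks $i$ and $i+1$ by $Q_i$ and its two socket edges.

**Step 6: completion.** By Lemma 6, partition $G-V(C)$ into $o(n)$ PC paths, including those of $F_0$. Regard each path as an edge or loop joining the components of its sockets. Changing the socket at a switch changes the degree parity of both components in its profile. These profiles form a spanning tree, so we can make every degree even. The multigraph then decomposes into cycles of length at most three. Absorb each using a different tuple. ∎

## 4. Classification of barriers

From now on, suppose there is a barrier. Let $y,p,z,w,x,s$ be the limiting densities of its classes.

**Lemma 8.** *One of the following holds, with all unlisted densities zero.*

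* **A.** $1/5\le\alpha\le1/3$, $(y,x,z)=(\alpha,2\alpha,1-3\alpha)$ and $\rho=\tau/2+2\alpha^2/\tau$.
* **B.** $\rho=1/2$, $0\le y=s\le1/5$ and $z=1-2y$.
* **C.** $\rho=1/2$, $0<p=x<1/2$ and $z=1-2p$.
* **D.** $\rho=1/2$ and $p=x=1/2$.

*Proof.* Put $\Delta=2y+p-x-2s\ge0$. Since $w<1$, we have $y+p+z>0$. The arc rule gives
$$\rho\le z/2+x+s.\tag{2}$$
To see this, count arcs with tail in $Z$ if $z>0$, and with tail in $Y\cup P$ otherwise. Equivalently, $2\rho-1\le y-w-s-\Delta$. If $y=0$, this gives B, C or D.

Suppose $y>0$. Almost all vertices of $Y$ have only $o(n)$ neighbours in $Y\cup P\cup W$, so $a:=y+p+w\le\alpha$. Put $b=a-s$ and $t=x+z=1-a-s$. Since $y\ge w+s+\Delta$, we have $b\ge0$, and $b=0$ gives B.

Let $b>0$. We have $x+p+w=2b-w-\Delta$. Counting arcs with tail in $X\cup Z$ gives
$$\rho t\le ts+t^2/2+x^2/2+x(p+w)\le ts+t^2/2+2b^2.\tag{3}$$
Also $b/t\le\alpha/\tau$, with equality only if $a=\alpha$ and $s=0$. By (3) and (1),
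$$0\le2\rho-1\le b(4b/t-1)\le b(4\alpha/\tau-1)\le\alpha(4\alpha/\tau-1)\le2\rho-1.$$
So equality holds in (3) and in all these inequalities after the first. This gives A. ∎

The equalities determine the structure. In A, (3) is tight. In B and C, (2) is tight. In C and D, count all arcs: there are at least $n^2/2$, while, apart from negative edges, a pair carries none inside $P$, at most two inside $X$, and at most one otherwise. So this count is tight too. In a tight count, almost all pairs carry the maximum number of arcs allowed, and almost all the vertices counted have outdegree $(\rho+o(1))n$.

Thus the following statements hold at almost every vertex, with $o(n)$ exceptions or error. In- and out-neighbours now refer to $\Rightarrow$.

* **All cases.** Pairs inside $X$ satisfy $\leftrightarrow$. Pairs in $X\cup Z$ meeting $Z$ satisfy $\Rightarrow$ in one direction. So a vertex of $Z$ shares its colour $f$ with only $o(n)$ vertices of $X\cup Z$.
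* **A.** We have $Y\Rightarrow X\cup Z$. A vertex of $X$ has $(\rho-2\alpha)n=z^2n/(2\tau)$ out-neighbours and $(\tau-\rho)n$ in-neighbours in $Z$. A vertex of $Z$ has at least $(\rho-z)n\ge n/10$ out-neighbours in $X$.
* **B, C.** All semidegrees inside $Z$ are $zn/2$. In B, $Z\to S$. In C, $P\Rightarrow Z\Rightarrow X$.
* **C, D.** Pairs between $P$ and $X$ satisfy $\Rightarrow$ in one direction. Those directed from $X$ to $P$ form a regular bipartite graph of degree $zn/2$. Hence $p\ge1/4$. A vertex of $P$ lies on at least $(p-1/5)n$ *$P$-edges*, meaning edges $uv$ inside $P$ with $c(uv)=f(u)=f(v)$.

## 5. Exceptional vertices and negative edges

Let $\xi\to0$ sufficiently slowly, and put $\theta=\sqrt\xi$. Then $|\omega(V)|\le\xi n$. There is a set $R$ of at most $\xi n$ vertices, containing all classes of density zero, such that every other vertex has at most $\xi n$ negative edges and satisfies the statements above with error at most $\xi n$. Call the vertices outside $R$ *typical*.

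**Lemma 9.** *The potential can be changed on $R$ so that every vertex lies on $o(n)$ negative edges and the following holds.*

**(E)** *For every vertex $v$ and colour $\kappa$, there are at least $\theta n$ typical neighbours $u$ with $c(vu)\ne\kappa$ and $\phi(u,c(vu))\le\phi(v,\kappa)-\omega(v)$.*

*Afterwards $P=W=X=\varnothing$ in case B, and $Y=\varnothing$ in cases C and D.*

*Proof.* For typical $v$, the following *standard steps* give $\Omega(n)$ choices of $u$, with equality in (E).

| $v$ | $\kappa=f(v)$ | $\kappa\ne f(v)$ |
|---|---|---|
| $Z$ | $v\Rightarrow u$, with $u\in X$ (A) or $Z$ (B, C) | $u\Rightarrow v$, with $u\in Y$ (A) or $Z$ (B, C) |
| $X$ | $v\leftrightarrow u\in X$ | $u\Rightarrow v$, with $u\in Y$ (A), $Z$ (C) or $P$ (D) |
| $P$ | $v\Rightarrow u$, with $u\in Z$ (C) or $X$ (D) | a $P$-edge $vu$ |

For $v\in Y$, use an edge $v\Rightarrow u\in X\cup Z$ avoiding $\kappa$; there are at least $(\rho-s-o(1))n$. For $v\in S$, use an edge avoiding $\kappa$ with $u\in Z$ and $u\to v$; there are at least $(z-1/2-o(1))n$.

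Now let $v\in R$. Call an edge $vu$ *$j$-good* if $u$ is typical and $\phi(u,c(vu))\le-j$. Let $\lambda(v)$ be the largest $j\in\{-1,0,1\}$ such that every colour is avoided by at least $\theta n$ $j$-good edges. The value $j=-1$ always qualifies.

Choose $f(v)$ to be a colour avoided by fewer than $\theta n$ of the $(\lambda(v)+1)$-good edges. Let $\mu(v)$ be the largest $j>\lambda(v)$ with at least $\theta n$ $j$-good edges of colour $f(v)$. If there is none, put $\mu(v)=\lambda(v)$ and reset $f(v)$ to an unused colour. Then (E) holds at $v$, and $v$ has at most $2\theta n+|R|$ negative edges.

In B, typical vertices take only the values $\pm1$, so the new values are also $\pm1$. In C and D, every vertex has at least $(1/20-o(1))n$ edges to typical vertices of $P$. These edges are $0$-good, so $\mu(v)\ge0$. ∎

Use this potential from now on. Put $D=-\omega(V)$, so $|D|=O(\xi n)$.

**Lemma 10.** *In case A there is a matching of $\max\{D,0\}$ negative edges. In cases B–D there is a matching of $\max\{D+1,0\}$ negative edges avoiding any four given vertices.*

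*Proof.* Let $N$ be the number of negative edges. They form a graph of maximum degree $o(n)$. By taking a maximal matching, it suffices to prove $26N\ge1+(D-1)n/3$ in A when $D\ge1$, and $N=\Omega((D+1)n)$ in B–D when $D\ge0$.

*Case A.* Put $a=|Y\cup P\cup W|$, $b=|S|$ and $t=n-a-b$. Then $|X\cup P\cup W|\le2a-2b-D$. The exact version of (3) is
$$2N\ge F(a,b,D):=t(r-b)-\binom t2-\binom{2a-2b-D}2.$$
Hypothesis (b) says that $F(n-d,0,1)\ge1$. Within distance $o(n)$ of that point, the partial derivatives of $F$ are, up to $o(n)$,
$$\partial_aF=-(\rho+5\alpha-1)n,\qquad\partial_bF=(4\alpha-\rho)n,\qquad\partial_DF=2\alpha n.$$
Here $1/2\le\rho\le2/3$ and $1/5\le\alpha\le1/3$. With $k=\max\{a-(n-d),0\}$, it follows that
$$2N\ge1+(D-1)n/3-2kn.$$
Every vertex of $Y$ has at least $k$ neighbours in $Y\cup P\cup W$, and all these edges are negative. So $2N\ge kn/6$. Combining the two bounds gives the required inequality.

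*Cases B and C.* Count arcs with tail in $Z$ and use $2r\ge n$. This gives
$$4N\ge|Z|\,\bigl(1+|Y|+|P|+|W|-|X|-|S|\bigr).$$
The bracket equals $1+D/2$ in B and is at least $1+D$ in C.

*Case D.* Put $m=|P\cup X\cup Z|$ and $m'=|P|+|X|-1$. Both are $n-o(n)$. Counting arcs with tail in $P\cup X\cup Z$ gives
$$rm\le\binom m2-\binom{|P|}2+\binom{|X|}2+m|S|+|X||W|+2N.$$
Since $2r\ge m+|W|+|S|$ and $|P|-|X|=D+2|S|\ge0$,
$$4N\ge m+Dm'+|S|(2m'-m)+|W|(m-2|X|)\ge m+Dm'.\qquad∎$$

From now on, $X,Y,Z,P,S$ denote only the typical vertices of each class. A prime denotes those not yet covered.

## 6. Cases A, B and C

The *cost* of a nontrivial PC path is the weight of its interior plus $\phi(v,c(e))$ for each end $v$ with end edge $e$. The cost of a single edge is its value. Extending a path by (E) does not increase its cost, and a standard step preserves it.

In case A, a *piece* is a nontrivial PC path with both ends in $X$ whose edge at each end $v$ has colour $f(v)$. In B and C, it is a nontrivial PC path with both ends in $Z$. Any nontrivial PC path extends to a piece by at most one application of (E) and three standard steps at each end. We can avoid any $O(\xi n)$ other vertices while doing so, since $\xi=o(\theta)$.

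**Lemma 11.** *For any integer $0\le k\le\xi n$, there are $O(\xi n)$ disjoint pieces of bounded length that cover $R$ and have total cost $\omega(V)+2k$.*

*Proof.* Extend $\max\{D,0\}$ disjoint negative edges to disjoint pieces. At each uncovered $v\in R$, (E) with $\kappa\ne f(v)$ gives an edge of value at most $0$; extend it to a piece. The total cost now lies between $-O(\xi n)$ and $\omega(V)$.

Raise it to the required value by adding disjoint paths of the following kinds, extended by standard steps.

* In A with $z>0$, an edge $u\Rightarrow v$ from $X$ to $Z$ has cost $1$.
* In A with $z=0$, a PC path $u'\leftrightarrow u\leftrightarrow u''$ in $X$ has cost $1$. These exist because $x=2/3$ and each colour occupies at most $(1/3+o(1))n$ edges at $u$.
* In B and C, take $u\Rightarrow u',u''\in Z$ with $f(u')\ne f(u'')$. In C, choose $u\in P$, for cost $1$. In B, choose $u\in Z$, for cost $2$. This suffices because all costs and weights in B are even. ∎

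Take these pieces with $k=0$.

### Case A

Here the cost of a piece equals its total weight, so $|X'|=2|Y'|$.

We partition $X'\cup Z'$ into $|X'|$ directed $\Rightarrow$-paths, possibly trivial, each ending in $X'$. We require that no value of $f$ occurs on more than $|Y'|$ of their initial vertices.

At most one class $K\subseteq X'$ of equal $f$-values has size above $|Y'|$. Suppose it exists. A vertex of $Y$ has degree $(\tau+o(1))n$ and sends one colour to almost all of $K$. So $|K|\le(\tau-\rho+o(1))n\le2|Y'|$, and in particular $z>0$.

Choose $|K|-|Y'|$ vertices of $K$ at random. With high probability, every vertex of $Z'$ retains $\Omega(n)$ out-neighbours among the unchosen vertices of $X'$. Each chosen vertex has $(\tau-\rho-o(1))n$ in-neighbours in $Z'$, so we can greedily give the chosen vertices distinct predecessors.

Whether or not $K$ exists, (T3) partitions the rest of $Z'$ into $o(n)$ directed paths. Extend these greedily to distinct unchosen vertices of $X'$, and leave the other vertices of $X'$ as trivial paths. The requirement holds, since an $f$-value occurring in $Z$ occurs only $o(n)$ times in $X\cup Z$.

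We can therefore pair the initial vertices so that each pair has two different $f$-values. By Hall's theorem, assign distinct vertices $u\in Y'$ to the pairs $\{v,v'\}$ with $u\Rightarrow v,v'$. Now $V$ is partitioned into $\Omega(n)$ pieces.

Orient each piece. Join one piece to another if the last vertex of the first and the first vertex of the second satisfy $\leftrightarrow$. Every piece misses only $o(n)$ others in each direction, so (T2) gives a PC Hamilton cycle.

### Directed pieces in cases B and C

Call an end $v$ of a piece an *out-end* if its edge has colour $f(v)$, and an *in-end* otherwise. The cost of a piece is its weight, plus its number of out-ends, minus its number of in-ends. So, while the total cost is $\omega(V)$,
$$\#\text{out-ends}-\#\text{in-ends}=\omega(\text{uncovered vertices}).\tag{4}$$

Suppose the right side is zero and only $o(n)$ vertices are covered. Then we can make every piece *directed*, with one end of each kind. To do so, join each out–out piece to an in–in piece by a $\Rightarrow$-path of length at most three in $Z$.

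Such a path exists. The relevant unused out-neighbourhood $A$ and in-neighbourhood $A'$ each have size $(z/2+o(1))n$. If they are disjoint, they cover almost all of $Z$. A vertex of $A$ with at most $|A|/2$ out-neighbours in $A$ then has one in $A'$.

### Case B

Cover $o(n)$ vertices of $Y'$ or $S'$ by pieces of cost zero, using standard steps, so that $|Y'|=|S'|$. By (4), make all pieces directed.

Reserve each vertex of $Z'$ independently with probability $1/20$, obtaining a set $Z^*$. We may assume that $|Z^*|\le(1/20+o(1))n$, that every vertex of $Z$ has $(1/2+o(1))|Z^*|$ in- and out-neighbours in $Z^*$, and that every standard step has $\Omega(n)$ choices in $Z^*$.

If $y>0$, we cover $Y'\cup S'$ by one directed piece as follows. For $v\in S'$, let $\kappa(v)$ be a most frequent colour from $v$ to $Z$. Let $M_1$ be a maximal matching of edges $uv$ with $u\in Y'$, $v\in S'$ and $c(uv)\ne\kappa(v)$. Extend it to a maximal matching $M$ between $Y'$ and $S'$. A vertex of $Y'$ has at most $(1/5-y+o(1))n$ non-neighbours in $Z\cup S$, so
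$$|M|\ge(2y-1/5-o(1))n.$$

Regard $M$ as a path system spanning $Y'\cup S'$. Repeatedly join an end $v\in S'$ to an end $u\in Y'$ of another path by $u\Rightarrow a\to v$, with a new vertex $a\in Z'\setminus Z^*$. Choose $v\notin V(M_1)$ whenever possible. The paths alternate between $Y'$ and $S'$ when $Z$ is suppressed, and $|Y'|=|S'|$. So, while two paths remain, such a $v$ exists and has a partner $u$. We count the choices of $a$.

* Suppose $v\notin V(M_1)$. By maximality of $M_1$, at least $(1/2-y-o(1))n-|M_1|$ edges from $v$ to $Z$ avoid $\kappa(v)$. At least as many avoid any other given colour. At most $2|S'|-|M_1|-|M|$ joins have been made.
* Suppose $v\in V(M_1)$. Its present edge avoids $\kappa(v)$, so at least $(z/2-o(1))n=(1/2-y-o(1))n$ edges to $Z$ avoid the colour of that edge. At most $2|S'|-|M|$ joins have been made.

The colour condition at $u$ excludes only $o(n)$ vertices. In both cases, the number of choices that keep the paths PC is at least
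$$(1/2-y)n-(2yn-|M|)-(1/5-y)n-n/20-o(n)\ \ge\ n/20-o(n).$$
We end with one path from $S'$ to $Y'$. Standard steps into $Z^*$ turn it into a directed piece.

By (T3), partition the uncovered vertices of $Z\setminus Z^*$ into $o(n)$ directed paths. Contract these paths and the pieces, keeping the in-neighbours of each start and the out-neighbours of each end. Together with the unused vertices of $Z^*$, they form a digraph satisfying (T4). Its Hamilton cycle gives a PC Hamilton cycle of $G$.

### Case C

By (4), $|X'|-|P'|$ is even. The arcs $X'\Rightarrow P'$ form an almost regular bipartite graph of linear degree. By König's edge-colouring theorem, they contain a matching missing only $o(n)$ vertices. Call its edges *dominoes*.

The number of missed vertices is even, so pair them arbitrarily. Each pair, together with one or two fresh dominoes, can be repartitioned into $P$-edges and $\leftrightarrow$-edges of $X$:

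* For a mixed pair, join each vertex to the vertex of its own class in one domino.
* For a pair within one class, join its vertices to the vertices of that class in two dominoes, and join the other two ends.

Greedy choices suffice, because vertices of $P$ lie on $\Omega(n)$ $P$-edges and $X$ is almost complete under $\leftrightarrow$.

These new edges have value zero. Extend them by standard steps into $Z$. Only dominoes and vertices of $Z$ now lie outside the pieces, and they have total weight zero. By (4), make all pieces directed.

Contract the pieces and dominoes. The resulting $\Rightarrow$-digraph has $(1-p+o(1))n$ vertices. Up to $o(n)$, a domino has both semidegrees $(z+p-z/2)n=n/2$, and every other vertex has both semidegrees $(p+z/2)n=n/2$. So (T2) gives a PC Hamilton cycle.

## 7. Case D

Here we must correct both an imbalance and a parity. Call the $P$-edges and the $\leftrightarrow$-edges of $X$ *inner*, and the edges $P\Rightarrow X$ *cross*. At any vertex, an inner edge and a cross edge have different colours.

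A two-edge PC path is *spare* if it consists of two cross edges meeting in $P$, or two inner edges meeting in $X$. We may assume that there are either $\Omega(n^3)$ or $o(n^3)$ spare paths. Call the latter the *symmetric case*.

In the symmetric case, almost every $v\in P$ has one colour $f'(v)$ on almost all its cross edges. Almost every $v\in X$ has one colour $f'(v)$ on almost all its inner edges. Exchanging the classes $P,X$ and using $f'$ gives a second barrier of kind D. We apply Section 5 to both barriers with a common set $R$. We call an edge inner or cross only if it is so for both. This affects only the $o(n)$ errors.

Give each typical vertex two *slots*, with values in $\mathbb Z\times\mathbb Z_2$:

| | inner slot | cross slot |
|---|---|---|
| $P$ | $(0,1)$ | $(1,0)$ |
| $X$ | $(0,0)$ | $(-1,0)$ |

The two slots joined by an inner or cross edge have sum zero. The first coordinates of the slots of $v$ sum to $-\omega(v)$.

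At each typical vertex, choose an edge avoiding both a most frequent inner colour and a most frequent cross colour. Lemma 4 gives $v_1\in P$ and $v_2\in X$ whose chosen edges $e_1,e_2$ are disjoint or form a PC path from $v_1$ to $v_2$. Let $M$ be the matching from Lemma 10, disjoint from $e_1,e_2$. In the symmetric case, also take such a matching $M'$ for the second potential. Let $U$ consist of $R$ and the vertices of all these edges. Then $|U|=O(\xi n)$.

A *configuration* is a PC linear forest in which every edge meets $U$, every vertex of $U$ has degree two, and every other vertex has degree at most one. An edge $vu$ of the forest with $u\notin U$ is a *leg*. Each leg must *occupy* one slot of $u$, in such a way that no edge at $u$ of the other kind has colour $c(vu)$.

This can always be arranged. At $u\in P$, occupy the inner slot exactly when $c(vu)=f(u)$. At $u\in X$, occupy the cross slot exactly when $c(vu)=f(u)$. With this rule, the occupied slot has first coordinate $-\phi(u,c(vu))$.

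The *residue* of a configuration is the sum of the unoccupied slots outside $U$. We seek a configuration of residue zero.

**Step 1: residue $(2h,0)$.** Start with $e_1,e_2$, and use (E) to supply all missing legs except those at $v_1,v_2$. At $v_i$, the remaining leg can be either inner or cross, by the choice of $e_i$. Modulo the subgroup generated by $(2,0)$, the two options differ by $(1,1)$ at $v_1$ and by $(1,0)$ at $v_2$. These elements generate the quotient $\mathbb Z_2^2$. So some configuration $F$ has residue $(2h,0)$, where $|h|=O(\xi n)$.

**Step 2: the case $h>0$.** Build a second configuration $F'$ from $M$, using (E) with fresh ends for all legs.

At $v\in U\setminus V(M)$, choose the first leg $vu$ with $\phi(u,c(vu))\le-\mu(v)$. Choose the second, of a different colour, with the corresponding value at most $-\lambda(v)$. At an edge $vv'\in M$, (E) gives two legs whose corresponding values total at most $-\omega(v)-\omega(v')-1$. Hence the residue of $F'$ has first coordinate at most $D-|M|\le-1$.

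At each $v\in U$, pair the two edges of $F$ with the two edges of $F'$ so that exchanging either pair alone keeps the two colours at $v$ distinct. To do this, pair edges of equal colour whenever there are any.

Since $M$ is disjoint from $e_1,e_2$, the change from $F$ to $F'$ splits into *moves* of three kinds:

* replace a leg by its partner leg;
* replace $e_i$ by its two partner legs;
* replace two legs by their partner edge of $M$.

Any subset of the moves yields a configuration, and their effects on the residue add. Each effect is a sum of two slot values, because the set of slot values is closed under negation. So a move that lowers the first coordinate has effect $(-2,0)$, $(-1,0)$ or $(-1,1)$.

These moves lower the first coordinate by at least $2h+1$ in total. Pair up the moves of effect $(-1,0)$, and likewise those of effect $(-1,1)$, leaving at most one of each. We obtain at least $h$ disjoint moves or pairs of moves with effect $(-2,0)$. Applying $h$ of them gives residue zero.

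**Step 3: the case $h<0$.** In the symmetric case, build $F'$ from $M'$ using the second potential and its rule for occupying slots. Its residue has first coordinate at least $1$, and Step 2 applies with signs reversed.

Otherwise, choose $2|h|$ disjoint spare paths outside $F$, all with middle vertex in the same class. Add them to $F$ and add their middle vertices to $U$. Each changes the residue by $(1,1)$ if that class is $P$, and by $(1,0)$ if it is $X$. The residue becomes zero.

**Step 4: completion.** Continue from the outer end of each leg along inner and cross edges alternately, starting with the kind of its unoccupied slot. Stop at a vertex of $X$ whose inner slot is unoccupied. This takes at most three steps, can be done disjointly, and preserves the sum of the unoccupied slots.

The ends now contribute zero to that sum. Therefore $|P'|=|X'|$ and $|P'|$ is even.

Every vertex of $P'$ lies on at least $(3/10-o(1))n>|P'|/2$ inner edges within $P'$. So these edges contain a perfect matching, by Dirac's theorem. By Hall's theorem, the cross edges between $P'$ and $X'$ also contain a perfect matching. Together, the two matchings partition $P'\cup X'$ into PC paths of the form $XPPX$.

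Now $V$ is partitioned into $\Omega(n)$ PC paths with ends in $X$, and each end can be continued by any inner edge. As in case A, (T2) joins them into a PC Hamilton cycle.

This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 3

Put $r=\lceil2n/3\rceil-1$ and $d=r+1$. Then $\delta(G)\ge d$, and (b) holds because $2n-2d-1<d$. Suppose that, in a sequence of such graphs, a vertex $v$ lies on no PC cycle of length $\ell$. For the first two cases, put $f(u)=c(vu)$ for $u\in N(v)$.

**$\ell=3$.** At least $|N(v)|r/2$ pairs in $N(v)$ have different $f$-values, and each such pair lacks an arc. Each $u\in N(v)$ lacks at most $n-2-r$ arcs to $V\setminus\{u,v\}$. Hence $r\le(2n-4)/3$, a contradiction.

**$\ell=4$.** Fix $a\ne v$. For $u\in N(v)$ with $u\to a$, any two of the pairs $(f(u),c(ua))$ agree in some coordinate. So they all agree in one coordinate, and there are at most $n-1-r\le n/3$ such $u$. Summing over $a$ gives $r^2\le n^2/3$, a contradiction.

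**$5\le\ell\le(1-\eta)n$ for a fixed $\eta>0$.** Choose $U\subseteq V\setminus\{v\}$ at random with density $\eta/2$. We may assume that every vertex has at least $(2/3-o(1))|U|$ edges to $U$ avoiding any given colour, and likewise for $V\setminus U$.

Any two path ends can be joined properly through exactly three vertices of $U$, avoiding any $o(n)$ vertices. To see this, take sets $A,A'\subseteq U$ of $\lfloor0.65|U|\rfloor$ available continuations of the two ends. Each continuation has at least $(2/3-o(1))|U|$ proper next edges to available vertices of $U$. So some available vertex receives more than $0.84|U|$ of these edges, counted once for each of $A,A'$. It receives at least $0.19|U|$ from each set, and more than $0.42|U|$ from one. Each colour occupies at most $(1/3+o(1))|U|$ of its edges to $U$. We can therefore choose one edge from each set with different colours.

Add $o(n)$ universal vertices to $G-U$, using new distinct colours, so that the resulting graph has $\delta_1^c$ at least two thirds of its order. Theorem 1 then shows that $G-U$ has a partition into $o(n)$ PC paths. Join them through $U$ into one PC path. Take a subpath on $\ell-3$ vertices containing $v$, and close it through three unused vertices of $U$. This is a contradiction.

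**$\ell=n-k$ with $k=o(n)$.** If no subsequence has a barrier, delete $k$ vertices other than $v$. A barrier of the smaller graph would extend to $G$ by putting the deleted vertices in class $W$. So Proposition 5 gives the required cycle.

Otherwise, $\rho=2/3$ puts us in case A. Take $\xi\ge k/n$ and apply Lemma 11 with this $k$. Then $|X'|=2(|Y'|-k)$. Delete $k$ vertices of $Y'\setminus\{v\}$ and finish as in case A. We again obtain a PC cycle of length $\ell$ through $v$, a contradiction. ∎
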